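# Summability of Direct Correlations in the Critical Ising Model

Claude

*Autonomous unpublished manuscript*

## Abstract

The direct correlation function is essentially the convolution inverse of the pair covariance. It underlies the Ornstein–Zernike theory of fluids and governs the stability of inverse Ising problems. Since 1914 it has been assumed to remain short-ranged at the critical point, where the covariance itself is not summable. However, existing proofs for the nearest-neighbour Ising model require a noncritical state or a very high dimension. We prove that on $\mathbb Z^d$, for every $d\ge2$, the direct correlation function is absolutely summable at every temperature and field, with a bound that is uniform through the critical point. The same holds for the rows of the inverse Fisher information of all fields and nearest-neighbour couplings. The proof combines reflection positivity of the inverse with a spectral sum rule and needs no information on critical exponents. We also determine the absolute second moment up to constants, and show that it stays bounded up to the critical point for all $d\ge5$. Finally, we prove that a critical covariance asymptotic to a multiple of $|x|^{-(d-2+\eta)}$, with $0<\eta<2$, forces the predicted direct correlation tail $|x|^{-(d+2-\eta)}$. In the plane this gives the exponent $15/4$ unconditionally.

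## 1 Introduction

Whether direct correlations remain short-ranged at a critical point is one of the oldest questions about critical phenomena. Ornstein and Zernike (1914) wrote the pair correlation of a fluid as a sum over chains of a direct correlation function $c$. They explained critical opalescence by assuming that $c$ keeps a short range while the pair correlation becomes long-ranged. This assumption supports the standard closures of liquid theory (Hansen and McDonald, 2013). Its weak form says that $c$ is absolutely summable. Its strong form says that $c$ has a finite absolute second moment, which forces the anomalous dimension $\eta$ to vanish. Green (1960), Fisher (1964) and Stell (1968) argued that $c$ instead develops a power tail. The resulting prediction, $c(x)\propto|x|^{-(d+2-\eta)}$, preserves the weak form.

The same question arises in statistics. The inverse Fisher information of an Ising model gives the response of the fitted parameters to a change in the observed moments. Cocco and Monasson (2011, 2012) proposed that this matrix is short-ranged even at criticality. Their evidence consists of solvable examples, numerical experiments and the Ornstein–Zernike hypothesis itself. Exact locality is known for factorized models such as trees (Mastromatteo, 2013).

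Rigorous work has followed several routes. Cluster expansions construct $c$ at low density (Abraham and Kunz, 1977; Kuna and Tsagkarogiannis, 2018). Renewal methods give sharp asymptotics of the covariance at a fixed temperature above the critical one (Campanino et al., 2003); Ott and Velenik (2019) review this theory. At each noncritical point, exponential decay and Wiener's lemma imply that $c$ is summable, but they give no control as the critical point is approached. The lace expansion does provide a convolution equation at criticality (Sakai, 2007, 2022), although for nearest-neighbour interactions it needs $d$ to be sufficiently large.

Reflection positivity has recently given much information on the critical covariance itself. Aizenman and Duminil-Copin (2021) used spectral representations in both coordinate and diagonal directions. Duminil-Copin and Panis (2025) obtained lower bounds that are sharp for $d\ge5$. Closest in technique is Qiu (2026), who combined the two kinds of representation by analytic continuation to prove rotational invariance of the limiting two-point function in three dimensions. These statements do not bound the $\ell^1$ norm of the inverse, which requires estimates that can be summed over all scales.

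Here we prove the weak Ornstein–Zernike hypothesis for the nearest-neighbour Ising model in every dimension $d\ge2$, and obtain three further results. (1) Summability extends to the inverse Fisher information of all fields and nearest-neighbour couplings. (2) The strong hypothesis holds for all $d\ge5$, and for $d\ge3$ it is equivalent to mean-field growth of the critical susceptibility in a box. (3) The predicted power tail follows from a power law for the covariance, and therefore holds in the plane.

Section 2 introduces the model and explains the method. Section 3 states the bounds that hold throughout the phase diagram. Section 4 applies them to the critical lattice gas, and Section 5 to the inverse Ising problem. Section 6 describes what remains open.

## 2 Methodology

### 2.1 Direct correlations and Fisher information

Fix $d\ge2$ and $\beta,h\ge0$. Let $\langle\cdot\rangle$ be the plus state on $\{-1,1\}^{\mathbb Z^d}$ with formal weight
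$$\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x\Big).$$
Negative fields are covered by a spin flip. The critical point is $(\beta,h)=(\beta_c,0)$, and we write $G(x)=\operatorname{Cov}(\sigma_0,\sigma_x)$.

The occupation variables $(1+\sigma_x)/2$ form a lattice gas of some density $\varrho$. Its total correlation function $\mathfrak h$ is defined by $\varrho\delta_0+\varrho^2\mathfrak h=G/4$. The Ornstein–Zernike equation $\mathfrak h=c+\varrho\,c*\mathfrak h$ is equivalent to
$$c=\varrho^{-1}\delta_0-4\omega,\qquad \omega*G=\delta_0 .\tag{1}$$
We therefore work with $\omega$.

A *cell* is a site or an edge, and an edge is identified with its midpoint. Let $\mathbb L\subset\mathbb R^d$ be the set of cells. Put $T_u=\sigma_x$ if $u$ is the site $x$, and $T_u=\sigma_x\sigma_y$ if $u$ is the edge $\{x,y\}$. The Fisher information for the individual fields and couplings is
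$$C(u,w)=\operatorname{Cov}(T_u,T_w),\qquad u,w\in\mathbb L .$$
Its inverse will be denoted by $\Omega$.

### 2.2 Reflection positivity of the inverse

Two facts about the inverse do not deteriorate at criticality. First, the conditional law of a spin given its neighbours is logistic with bounded log-odds. This bounds $C$ from below, so the inverse has a bounded Fourier transform.

Second, reflection positivity (Fröhlich et al., 1978) says that the even extension of an observable across a mirror has at least the variance of its odd extension. Inversion reverses this order, so minus the inverse is again reflection positive. This is a lattice counterpart of the spectral representation of an inverse propagator (Lehmann et al., 1955).

### 2.3 A spectral sum rule

Reflection positivity gives a positive measure $\nu$ such that
$$-\omega(n,z)=\int\lambda^{n-2}e^{-iq\cdot z}\,\nu(d\lambda,dq),\qquad n\ge2,\ z\in\mathbb Z^{d-1}.$$
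Summability follows once $\int(1-\lambda)^{-d}d\nu$ is finite.

The diagonal mirrors confine $\nu$ to the cone $|q|_\infty\le32(1-\lambda)$. Because of this confinement, the last integral is controlled by
$$\int_{|k|<1}\frac{k\cdot\nabla\hat\omega(k)}{|k|^d}\,dk .\tag{2}$$
In polar coordinates, (2) is the integral of a radial derivative, so it is bounded by a multiple of $\sup|\hat\omega|$. Thus all scales are summed at once, without an estimate at any single scale.

## 3 Theoretical Assessment

### 3.1 Notation

All proofs are given in the Supplementary Material. The letter $A$ denotes a positive constant that depends only on $d$ and may change from line to line. The Euclidean norm is $|\cdot|$. For a kernel $K$, put $\|K\|_1=\sup_u\sum_w|K(u,w)|$. Once $\omega$ is known to be summable, define
$$f(k)=\sum_x\omega(x)e^{ik\cdot x},\qquad F(r)=f(re_1)-f(0),\qquad S_*=\sup_{0<r\le1}\frac{F(r)}{1-\cos r}.$$
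Finally, let $\chi_n=\sum_{|x|_\infty\le n}G(x)$.

### 3.2 Summability

The main result covers the whole phase diagram, including the critical point and the coexistence line.

**Theorem 1 (Summability).** *Let $d\ge2$, $\beta,h\ge0$ and $D=\cosh^2(2d\beta+h)$. There is a unique summable $\omega$ with $\omega*G=\delta_0$. There is also a unique symmetric kernel $\Omega$ on $\mathbb L$ with $\|\Omega\|_1<\infty$ and $\Omega C=I$. They satisfy*
$$\sum_x|\omega(x)|\le AD,\qquad \|\Omega\|_1\le AD^{2d+2}.$$

Neither bound involves the susceptibility or the correlation length.

### 3.3 Decay and second moment

The next theorem controls $|\omega|$ by the restriction of its Fourier transform to one axis.

**Theorem 2 (Decay and second moment).** *Let $d\ge2$ and $\beta,h\ge0$.*

*(i) For $x\ne0$, $\ |\omega(x)|\le A|x|^{-d}F(1/|x|_\infty)$.*

*(ii) With infinite values allowed, $\ dS_*\le\sum_x|x|^2|\omega(x)|\le AS_*$.*

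*(iii) If $d\ge3$, then $A^{-1}\le\chi_nf(e_1/n)\le A$ for all $n\ge1$. In particular, $|\omega(x)|\le A|x|^{-d}/\chi_{|x|_\infty}$ for $x\ne0$.*

Suppose that $G$ has a finite second moment, and put $\chi=\sum_xG(x)$ and $\xi_2^2=\chi^{-1}\sum_x|x|^2G(x)$. Then part (ii) reads
$$\frac{\xi_2^2}{\chi}\le\sum_x|x|^2|\omega(x)|\le A\,\frac{\xi_2^2}{\chi}.\tag{3}$$
Cancellation can therefore reduce the second moment of $\omega$ by at most a constant factor.

## 4 Critical Lattice Gas

### 4.1 Dimensions three and higher

Theorem 2 turns lower bounds on $G$ into upper bounds on the direct correlation function.

**Corollary 1.** *Let $d\ge3$ and $(\beta,h)=(\beta_c,0)$. For $|x|\ge2$,*
$$|\omega(x)|\le A\begin{cases}|x|^{-13/3},&d=3,\\ |x|^{-6}\log|x|,&d=4,\\ |x|^{-d-2},&d\ge5.\end{cases}$$
*Moreover, $\sum_x|x|^2|\omega(x)|<\infty$ if and only if $\inf_{n\ge1}\chi_n/n^2>0$. For $d\ge5$ and $h=0$, this second moment is bounded uniformly over $0\le\beta\le\beta_c$.*

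The last assertion is the strong Ornstein–Zernike hypothesis. It does not follow from the pointwise bound, which leaves a logarithmic divergence.

### 4.2 The critical tail

When $\eta>0$, a power law for $G$ determines the sign, exponent and amplitude of the tail. No error rate is needed.

**Theorem 3 (Critical tail).** *Let $d\ge2$. Suppose that $G(x)\sim a_0|x|^{s-d}$ as $|x|\to\infty$, where $a_0>0$ and $s=2-\eta\in(0,2)$. Then*
$$-\omega(x)\sim\frac{s\sin(\pi s/2)\,\Gamma(\frac{d+s}2)\,\Gamma(\frac{d-s}2)}{2\pi^{d+1}a_0}\;|x|^{-d-s}.$$

### 4.3 Example: the square lattice

At the planar critical point, $G(x)\sim a_0|x|^{-1/4}$ (Wu, 1966; Chelkak et al., 2015). Theorem 3 with $s=7/4$, together with (1), gives
$$c(x)\sim\frac{49}{16\pi^2a_0}\,|x|^{-15/4}.$$
Hence $\sum_{x\neq0}|x|^p|c(x)|$ is finite exactly when $p<7/4$.

## 5 Inverse Ising Problem

### 5.1 Model

Regard every field and every nearest-neighbour coupling as a separate parameter. A finitely supported change $\xi$ of the parameters changes the moments $(\langle T_u\rangle)_u$ by $C\xi$, to first order. The linearized maximum likelihood error for the parameter at $u$ is the sample mean of
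$$\psi_u=\sum_w\Omega(u,w)\,(T_w-\langle T_w\rangle).$$

### 5.2 Stability at criticality

Theorem 1 shows that the linearized inverse problem is stable in every $\ell^p$ norm.

**Corollary 2.** *Let $B=AD^{2d+2}$ be the bound in Theorem 1. Then $\|\xi\|_{\ell^p}\le B\|C\xi\|_{\ell^p}$ for all finitely supported $\xi$ and $1\le p\le\infty$. The series defining $\psi_u$ converges uniformly, and $|\psi_u|\le2B$. Among all square-integrable $\psi$ with $\operatorname{Cov}(\psi,T_w)=\mathbf 1\{w=u\}$ for every $w$, the function $\psi_u$ has the least variance.*

Thus the efficient influence function is bounded and quasilocal even at the critical point.

## 6 Discussion

The uniform bound behind Theorem 1 is Lemma 5, which applies to any covariance satisfying Assumption 1. The Ising model enters that theorem only through the verification of this assumption and the limit $h\downarrow0$.

The method has limits. It relies on reflection positivity, so it does not cover continuum fluids or general finite-range interactions. Cocco and Monasson also allow a parameter for every pair of sites, whereas our result concerns the known nearest-neighbour graph. Corollary 2 is a linearized statement in infinite volume.

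We have not decided the strong hypothesis for $d=3,4$, but Corollary 1 reduces it to the growth of $\chi_n$. For $d=3$, the estimate $G(x)=o(1/|x|)$ would show that it fails. Recent announcements of such strict decay are listed in the bibliography of arXiv:2612.27027, and we do not rely on them.

---

# Supplementary Material

Section S1 proves Theorem 1 and Corollary 2. Section S2 proves Theorems 2 and 3 and Corollary 1.

## S1 Proofs for summability

### S1.1 Notation and assumptions

Let $X$ be $\mathbb Z^d$ or $\mathbb L$. Put $o_0=0$ and $o_a=e_a/2$ for $1\le a\le d$. The cells in $o_a+\mathbb Z^d$ have *type* $a$, and only type $0$ occurs when $X=\mathbb Z^d$.

A real symmetric kernel on $X$ is *invariant* if it is preserved by integer translations and by signed permutations of the coordinates. For a summable invariant $K$, define the Hermitian matrix
$$\hat K_{ab}(k)=\sum_{w\in o_b+\mathbb Z^d}K(o_a,w)e^{ik\cdot(w-o_a)}.$$
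Products of kernels correspond to products of these matrices. The diagonal entries are even and $2\pi$-periodic in each coordinate.

A *root* is a vector $\pm e_i$ or $\pm e_i\pm e_j$ with $i\neq j$. Let $\theta_\alpha$ be the reflection in $\alpha^\perp$, and let $\theta'u=(1-u_1,u_2,\dots,u_d)$. We write $(\cdot,\cdot)$ for the inner product of $\ell^2(X)$.

**Assumption 1.** The kernel $C$ on $X$ is invariant and satisfies the following for finitely supported real $\xi$.

- **(A1)** $\|C\|_1<\infty$ and $C(u,u)\le1$.
- **(A2)** $(\xi,C\xi)\ge v(\xi,\xi)$, where $0<v\le1$.
- **(A3)** For each root $\alpha$, $(\xi\circ\theta_\alpha,C\xi)\ge0$ if $\xi$ is supported in $\{\alpha\cdot u\ge0\}$.
- **(A4)** $(\xi\circ\theta',C\xi)\ge0$ if $\xi$ is supported in $\{u_1\ge1\}$.

We call a kernel *admissible* if it is invariant, summable, and satisfies (A3) for $\xi$ supported in the open half-spaces $\{\alpha\cdot u>0\}$.

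For a root $\alpha$ and $q\perp\alpha$, we have $\hat K_{ab}(q+t\alpha)=\sum_s\kappa_{ab}(s)e^{ist}$, where
$$\kappa_{ab}(s)=\sum_{\substack{w\in o_b+\mathbb Z^d\\ \alpha\cdot(w-o_a)=s}}K(o_a,w)e^{iq\cdot(w-o_a)},\qquad s\in\alpha\cdot(o_b-o_a)+\mathbb Z .$$
These coefficients satisfy $|\kappa_{ab}(s)|\le\sup_k\|\hat K(k)\|$ and $\kappa_{ab}(-s)=\overline{\kappa_{ba}(s)}$. Let $s_a\in\{1/2,1\}$ be congruent to $\alpha\cdot o_a$ modulo $1$, and put $s_{ab}=s_a+s_b$.

### S1.2 Preliminary results

We use the FKG and GHS inequalities, the mixing of the plus state, and its right-continuity in $h$ (Friedli and Velenik, 2017, Chapter 3).

**Lemma 1.** *For $h>0$, the Ising covariance satisfies Assumption 1, with $v=1/(2D)$ on $\mathbb Z^d$ and $v=1/\{(8d+2)D^2\}$ on $\mathbb L$. For fixed $\beta$, $C(u,w)\to0$ as $|u-w|\to\infty$, uniformly in $h\ge0$.*

*Proof.* Let $Z_u$ be the sum of the spins in the cell $u$. The functions $Z_u\pm T_u$ are increasing. As in Lebowitz (1972), FKG therefore gives
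$$|C(u,w)|\le\operatorname{Cov}(Z_u,Z_w).$$
By GHS, the magnetization in a box with plus boundary condition is concave in $h\ge0$. It takes values in $[0,1]$, so its derivative is at most $1/h$. Fatou's lemma gives $\sum_xG(x)\le1/h$, and (A1) follows. GHS also shows that $G(x)$ is nonincreasing in $h\ge0$. Mixing at $h=0$ then gives the last assertion.

For (A2), condition on the odd sublattice. The even spins become independent, with variances at least $1/D$. Hence
$$(\xi,C\xi)\ge D^{-1}\sum_{x\ \mathrm{even}}\langle Y_x^2\rangle,\qquad Y_x=\xi_x+\sum_{y\sim x}\xi_{xy}\sigma_y .$$
On $\mathbb Z^d$ there are no edge terms, and averaging over the two sublattices finishes the argument. On $\mathbb L$, let $\bar Y_x$ be the conditional mean of $Y_x$ given the even spins. Then
$$\langle Y_x^2\rangle\ge\langle\bar Y_x^2\rangle+D^{-1}\sum_y\xi_{xy}^2,\qquad \xi_x^2\le2\bar Y_x^2+4d\sum_y\xi_{xy}^2 .$$
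Thus $\xi_x^2+\sum_y\xi_{xy}^2\le(4d+1)D\langle Y_x^2\rangle$, and we again average over the sublattices.

For (A3), note that $\alpha\cdot x$ changes by at most $1$ along an edge. Thus no edge joins the two open half-spaces, and $Y=\sum_u\xi_uT_u$ depends only on spins with $\alpha\cdot x\ge0$. In a symmetric box, the two sides are conditionally independent and identically distributed given the spins in the mirror. The covariance of $Y$ and its reflection is therefore the variance of a conditional expectation, which is nonnegative.

Condition (A4) is the usual reflection positivity through bonds, obtained by expanding $e^{\beta\sigma_x\sigma_y}=\cosh\beta+\sigma_x\sigma_y\sinh\beta$ on the crossing edges. Both inequalities pass to the infinite-volume limit. ∎

**Lemma 2.** *Under Assumption 1, $K=-C^{-1}$ is admissible and $0\preceq-\hat K\preceq v^{-1}I$. If $X=\mathbb Z^d$, then $K$ also satisfies (A4).*

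*Proof.* By (A2), $\hat C\succeq vI$. Wiener's lemma and Cramer's rule show that $C^{-1}$ is summable, and it inherits invariance from $C$.

Let $\theta=\theta_\alpha$, let $\xi$ be supported in $\{\alpha\cdot u>0\}$, and put $\xi_\pm=\xi\pm\xi\circ\theta$. The vector $\zeta_+=C^{-1}\xi_+$ is even under $\theta$. We can therefore write $\zeta_+=\zeta+\zeta\circ\theta$ with $\zeta$ supported in $\{\alpha\cdot u\ge0\}$. Put $\zeta_-=\zeta-\zeta\circ\theta$.

The supports give $(\xi_-,\zeta_-)=2(\xi,\zeta)=(\xi_+,\zeta_+)$. Condition (A3) extends to $\ell^2$ by continuity and gives $(\zeta_-,C\zeta_-)\le(\zeta_+,C\zeta_+)$. Consequently,
$$(\xi_-,C^{-1}\xi_-)\ge2(\xi_-,\zeta_-)-(\zeta_-,C\zeta_-)\ge2(\xi_+,\zeta_+)-(\zeta_+,C\zeta_+)=(\xi_+,C^{-1}\xi_+).$$
This says that $(\xi\circ\theta,K\xi)\ge0$.

If $X=\mathbb Z^d$, the set $\{u_1\ge1\}$ and its image under $\theta'$ partition $X$. The same argument then applies with $\theta'$ and (A4). ∎

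The next lemma is the standard transfer operator construction, written for several types of cells.

**Lemma 3.** *Let $K$ be admissible, let $q\perp\alpha$, and suppose that $|\kappa_{ab}(s)|\le M$ for all $a,b,s$. There are complex measures $\mu_{ab}$ on $[-1,1]$, of total variation at most $M$, with $\kappa_{ab}(s_{ab}+n)=\int\lambda^nd\mu_{ab}$ for $n\ge0$. For real $t\notin\pi\mathbb Z$,*
$$\hat K_{ab}(q+t\alpha)=\sum_{|s|<s_{ab}}\kappa_{ab}(s)e^{ist}+\int\frac{e^{is_{ab}t}\,d\mu_{ab}}{1-\lambda e^{it}}+\int\frac{e^{-is_{ab}t}\,d\overline{\mu_{ba}}}{1-\lambda e^{-it}}.\tag{S1}$$
*The right side is holomorphic for $\operatorname{Re}t\notin\pi\mathbb Z$. For $|\operatorname{Im}t|\le1$ it is bounded by $AM/|\sin\operatorname{Re}t|$.*

*If $\alpha=e_i$, then $\mu_{aa}$ is nonnegative, has no atoms at $\pm1$, and is weakly continuous in $q$. Moreover,*
$$|\kappa_{ab}(s_{ab}+n)|\le\int|\lambda|^n\,d(\mu_{aa}+\mu_{bb}).\tag{S2}$$
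*If $\alpha=e_i$ and $K$ satisfies (A4), all $\mu_{ab}$ are supported in $[0,1]$.*

*Proof.* A *layer* $(a,r)$, with $r\in\{s_a,s_a+1,\dots\}$, is the set of cells of type $a$ with $\alpha\cdot u=r$. Let $a^*$ be the type of $\theta_\alpha o_a$, and note that $s_{a^*}=s_a$. On formal combinations of layers, define a form by
$$[(a,r),(b,r')]=\sum_{w\in(b,r')}K(\theta_\alpha u,w)e^{iq\cdot(w-u)}=\kappa_{a^*b}(r+r'),\qquad u\in(a,r).$$
This form is nonnegative. Indeed, apply (A3), which extends to complex vectors, to combinations of the functions $e^{iq\cdot u}$ restricted to large boxes in the layers. Then divide by the size of the boxes and use summability.

The shift $U(a,r)=(a,r+1)$ is symmetric for this form. Repeated use of Cauchy–Schwarz gives
$$\|Uy\|\le\|y\|^{1-2^{-j}}\|U^{2^j}y\|^{2^{-j}}.$$
The entries of the form are bounded, so $\|U^ny\|$ is bounded in $n$, and hence $\|Uy\|\le\|y\|$. After removing null vectors and completing, $U$ is a self-adjoint contraction. Let $\mathsf E$ be its spectral measure, let $y_a=(a,s_a)$, and set
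$$\mu_{ab}=[y_{a^*},\mathsf E(\cdot)y_b].$$
These measures have the stated moments, and $\|y_a\|^2\le M$ bounds their total variation. Abel summation gives (S1). The bound on its right side follows from $|1-\lambda e^{\pm it}|\ge|\sin\operatorname{Re}t|$ for real $\lambda$.

If $\alpha=e_i$, then $a^*=a$. Thus $\mu_{aa}\ge0$, and (S2) follows from Cauchy–Schwarz. The moments are continuous in $q$ and tend to zero as $n\to\infty$. This gives weak continuity and excludes atoms at $\pm1$. Finally, $\theta_{e_1}u=\theta'(u+e_1)$, so (A4) gives $[y,Uy]\ge0$ by the same limit over boxes. ∎

We now use the diagonal mirrors to restrict the support of the axial measures. Two families of mirrors are also combined analytically in Qiu (2026). Our argument uses the method of Bernstein (1912) for separately analytic functions.

**Lemma 4.** *Let $K$ be admissible, $\alpha=e_1$ and $q\in\{0\}\times[-\pi,\pi]^{d-1}$.*

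*(i) The measure $\mu_{aa}$ is supported in $\{1-\lambda\ge|q|_\infty/32\}$.*

*(ii) If $K=-C^{-1}$ with $C$ as in Assumption 1, then $\mu_{aa}$ is also supported in $\{1+\lambda\ge v/A\}$.*

*Proof.* Put $\varphi(t)=\hat K_{aa}(q+te_1)$ and let $t_0\in\{0,\pi\}$.

*Step 1.* Suppose that $\varphi$ extends holomorphically to $|t-t_0|<\rho\le1$. In the lower half of this disc, the first and last terms of (S1) are holomorphic. With $z=e^{-it}$, the Cauchy transform $\int(z-\lambda)^{-1}d\mu_{aa}$ therefore extends holomorphically across the interval $e^{it_0}(e^{-\rho},1)$. By Stieltjes inversion, $\mu_{aa}$ does not charge this interval.

*Step 2.* Suppose that, for some $j\ge2$, both numbers $(t_0\pm q_j)/2$ are at distance at least $\rho>0$ from $\pi\mathbb Z$. We claim that $\varphi$ extends holomorphically to $|t-t_0|<\rho/8$. For $y,y'\in[-1,1]$, set
$$g(y,y')=\hat K_{aa}\Big(q+t_0e_1+\frac\rho8\,y\,(e_1+e_j)+\frac\rho8\,y'(e_1-e_j)\Big).$$
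Apply Lemma 3 to the orthogonal roots $e_1\pm e_j$. When either variable is fixed in $[-1,1]$, the function $g$ extends in the other to the disc of radius $4$, with a common bound $M'$.

Let $g_{mn}$ be the double Chebyshev coefficients of $g$. The disc contains the Bernstein ellipse of parameter $4$, so the one-variable coefficient estimate, applied in either variable, gives
$$|g_{mn}|\le4M'4^{-\max(m,n)}\le4M'2^{-m-n}.$$
The double series converges locally uniformly on the product of two open Bernstein ellipses of parameter $2$. This product contains $\{|y|,|y'|<3/4\}$. Setting $y=y'$ proves the claim.

*Step 3.* For (i), we may assume $q\ne0$. Take $t_0=0$ and $\rho=|q|_\infty/2$ in Step 2. Step 1 then gives $1-\lambda\ge1-e^{-|q|_\infty/16}\ge|q|_\infty/32$ on the support.

*Step 4.* For (ii), suppose first that $|q_j|\le\pi/2$ for some $j\ge2$. Then Steps 2 and 1 apply with $t_0=\pi$, starting from $\rho=\pi/4$.

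Otherwise, $|q_j|>\pi/2$ for every $j\ge2$. We apply Lemma 3 to $C$, whose axial measures lie on $[0,1]$. Since $\hat C_{aa}\ge0$, its Fourier coefficients along a coordinate line are bounded by its mean on that line. So is the mass of the corresponding measure. Also, $|1-\lambda e^{it}|\ge1$ when $\lambda\ge0$ and $\cos\operatorname{Re}t\le0$. By (S1), if $\pi/2\le|k_j|\le\pi$, then $\hat C_{aa}(k)$ is at most $5$ times its mean over $k_j$.

Apply this for $j=2,\dots,d$ and then average over $k_1$. We obtain
$$\frac1{2\pi}\int_{-\pi}^{\pi}\hat C_{aa}(q+te_1)\,dt\le5^{d-1}C(o_a,o_a)\le5^{d-1}.$$
Since $\hat C$ is positive semidefinite, Lemma 3 holds for $C$ on this line with $M=5^{d-1}$. Thus $\hat C(q+te_1)$ is holomorphic and bounded by $A$ on $|t-\pi|<1$. At $t=\pi$ it is at least $vI$. Cauchy's estimate shows that it remains invertible on $|t-\pi|<v/A$. Hence $\varphi$ is holomorphic there, and Step 1 completes the proof. ∎

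**Lemma 5.** *Under Assumption 1, $\|C^{-1}\|_1\le Av^{-d-1}$. If $X=\mathbb Z^d$, then $\|C^{-1}\|_1\le A/v$.*

*Proof.* Put $K=-C^{-1}$ and $M=1/v$. For $\alpha=e_1$, let
$$\nu_a(d\lambda,dq)=\mu_{aa}(d\lambda)\,\frac{dq}{(2\pi)^{d-1}},\qquad q\in\{0\}\times[-\pi,\pi]^{d-1}.$$
This measure has mass at most $M$.

If $|u-w|_\infty\ge2$, invariance lets us assume that $w_1-u_1=|u-w|_\infty=s_{ab}+n$, where $a,b$ are the types and $n\ge0$. Fourier inversion in $q$ and (S2) give $|K(u,w)|\le\int|\lambda|^nd(\nu_a+\nu_b)$. For fixed $u$, each $n$ arises from at most $A(n+1)^{d-1}$ cells $w$. Therefore
$$\|K\|_1\le AM+A\sum_a\int(1-|\lambda|)^{-d}\,d\nu_a .\tag{S3}$$

Fix $a$ and write $\varphi=\hat K_{aa}$ and $E=1-\lambda$. Let
$$P_\lambda(t)=\sum_{n\in\mathbb Z}\lambda^{|n|}e^{int}=\frac{1-\lambda^2}{1+\lambda^2-2\lambda\cos t}.$$
On a line in direction $e_i$, formula (S1) can be written as
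$$\varphi(q+te_i)=\int_{\lambda>1/2}\lambda^{-s_{aa}}P_\lambda(t)\,d\mu_{aa}+R(t),\qquad|R'(t)|\le AM\quad(0<|t|\le1).$$
Here $R$ collects trigonometric polynomials and the part $\lambda\le1/2$, on which $|1-\lambda e^{it}|\ge1/2$. For $\lambda>1/2$ and $|t|\le1$,
$$-tP_\lambda'(t)=\frac{2\lambda(1-\lambda^2)\,t\sin t}{\{E^2+2\lambda(1-\cos t)\}^2}\ge\frac{Et^2}{(E^2+t^2)^2}.$$
Consequently, for $|k|<1$ with $k_i\neq0$,
$$Q_i(k):=-k_i\partial_i\varphi(k)+AM|k_i|\ \ge\int_{\lambda>1/2}\frac{Ek_i^2}{(E^2+k_i^2)^2}\,d\mu_{aa}\ \ge0,\tag{S4}$$
where $\mu_{aa}$ belongs to the line through $k$ in direction $e_i$.

By weak continuity of these measures, $\varphi$ is $C^1$ in the unit ball away from the coordinate hyperplanes. For a unit vector $\vartheta$ with no zero coordinate and $0<\delta<1$,
$$\int_\delta^1\sum_iQ_i(r\vartheta)\,\frac{dr}r\le\varphi(\delta\vartheta)-\varphi(\vartheta)+AM\le AM .$$
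Let $\delta\downarrow0$ and integrate over $\vartheta$. All the $Q_i$ are nonnegative, so we obtain the sum rule
$$\int_{|k|<1}Q_1(k)\,|k|^{-d}\,dk\le AM .\tag{S5}$$

Insert (S4) into (S5), use Tonelli's theorem, and keep only $E\le1/(64d)$ and $k_1\in[E,2E]$. By Lemma 4(i), we then have $|k|\le32dE<1$ on the support. The integral over $k_1$ is at least $E^{-d}/A$. Hence
$$\int_{1-\lambda\le1/(64d)}(1-\lambda)^{-d}\,d\nu_a\le AM .$$

The rest of $\{\lambda\ge0\}$ contributes at most $AM$ to (S3). By Lemma 4(ii), the set $\{\lambda<0\}$ contributes at most $AMv^{-d}$. If $X=\mathbb Z^d$, this set has no mass, by Lemmas 2 and 3. ∎

### S1.3 Proof of Theorem 1

*Proof.* We treat $X=\mathbb Z^d$ and $X=\mathbb L$ together. For $h>0$, existence and the bounds follow from Lemmas 1 and 5.

For $h=0$, choose $h_j\downarrow0$ along which the inverses $\Omega_{h_j}$ converge entrywise to an invariant kernel $\Omega$. Fatou's lemma preserves the bound. The covariances $C_{h_j}$ converge entrywise to $C$ and, by Lemma 1, vanish at infinity uniformly in $j$. Since $\|\Omega_{h_j}\|_1$ is bounded, the tails of the sums in $\Omega_{h_j}C_{h_j}=I$ are uniformly small. Thus $\Omega C=I$.

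If $\Omega'$ is another summable solution, then $\Omega'=\Omega'(C\Omega)=(\Omega'C)\Omega=\Omega$. The sums may be interchanged because $C$ has bounded entries. ∎

This construction also shows that, for every $h\ge0$, the kernel $-\omega(y-x)$ is admissible and satisfies (A4), and that $f\ge0$. Each of these positivity properties passes to entrywise limits.

### S1.4 Proof of Corollary 2

*Proof.* The norm inequality follows from $\xi=\Omega(C\xi)$ and Schur's test. The convergence and the bound for $\psi_u$ follow from $|T_w-\langle T_w\rangle|\le2$. The identity $\Omega C=I$ gives $\operatorname{Cov}(\psi_u,T_w)=\mathbf 1\{w=u\}$. Any $\psi$ with this property satisfies $\operatorname{Cov}(\psi,\psi_u)=\Omega(u,u)=\operatorname{Var}\psi_u$. Cauchy–Schwarz now gives $\operatorname{Var}\psi\ge\operatorname{Var}\psi_u$. ∎

## S2 Proofs for decay and moments

### S2.1 Notation

We apply Lemmas 3 and 4(i) to $K(x,y)=-\omega(y-x)$ and omit the type indices. For every root, the single measure $\mu$ is nonnegative, and $\kappa$ is real and even. Let $\nu$ be the joint measure for $\alpha=e_1$, defined as in Lemma 5. It is supported in $\{0\le\lambda<1,\ |q|_\infty\le32(1-\lambda)\}$, and
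$$-\omega(x)=\int\lambda^{x_1-2}e^{-iq\cdot x}\,d\nu\qquad(x_1\ge2).\tag{S6}$$

Put $B_r=\{k:|k|_1\le r\}$ and $\varepsilon(k)=\sum_j(1-\cos k_j)$. For scalar $r$, put $\varepsilon(r)=1-\cos r$ and $S(r)=F(r)/\varepsilon(r)$.

Call a function $H$ on $B_r$ *root-monotone* if it is invariant under signed permutations and $H(q+t\alpha)$ is nondecreasing in $|t|$ for every root $\alpha$ and $q\perp\alpha$. For points of $B_r$, such a function satisfies
$$H(0)\le H(k)\le H(|k|_1e_1),\qquad H(te_1)\le H(q+t\alpha).\tag{S7}$$
To see this, note that setting a coordinate to zero does not increase $H$. Neither does bringing two coordinates closer while fixing their sum. Up to signed permutations, each inequality in (S7) is a sequence of these two moves.

### S2.2 Preliminary results

**Lemma 6.** *The function $f$ is nondecreasing in each $|k_j|\in[0,\pi]$, and it is root-monotone on $B_1$. On every line $q+t\alpha$ with $q\perp\alpha$, it is a concave function of $z=1-\cos t$, with*
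$$-\partial_z^2f=\int\frac{8(1-\lambda^2)}{\{(1-\lambda)^2+2\lambda z\}^3}\,d\mu\qquad(0<z<2).\tag{S8}$$
*In particular, $S$ is nonincreasing. For all $k\in\mathbb R^d$ and $0<r\le1$,*
$$0\le f(k)-f(0)\le A\min\{F(1),\,(1+|k|^2/r^2)F(r)\}.\tag{S9}$$

*Proof.* By (S1),
$$-f(q+t\alpha)=\kappa(0)+2\kappa(1)\cos t+\int\frac{P_\lambda(t)-1-2\lambda\cos t}{\lambda^2}\,d\mu,$$
where the integrand is extended continuously to $\lambda=0$. Differentiating twice in $z$ gives (S8).

For $\alpha=e_1$, condition (A4) and the limit over boxes in Lemma 3 show that the matrix $(\kappa(r+r'-1))_{r,r'\ge1}$ is positive semidefinite. The construction in that lemma then gives $\kappa(1+n)=\int\lambda^nd\tilde\mu$ for a nonnegative measure $\tilde\mu$ on $[-1,1]$. Hence
$$-f(q+te_1)=\kappa(0)+\int\frac{2(\cos t-\lambda)}{1+\lambda^2-2\lambda\cos t}\,d\tilde\mu .$$
The integrand is nondecreasing in $\cos t$. This proves monotonicity in each $|k_j|$.

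For $\alpha=e_1+e_2$, write a point of $B_1$ as $k=(t+y,t-y,k')$. On the same line, the value of $f$ at $t=\pi$ is
$$f(\pi-|y|,\pi-|y|,k')\ge f(k),$$
by periodicity and coordinate monotonicity. Concavity in $z$ now gives $\partial_zf\ge0$ at $k$ when $t\ne0$. Thus $f$ is root-monotone on $B_1$.

Finally, $g=f-f(0)$ is nonnegative and concave in each variable $1-\cos k_j$. Together with (S7), this gives
$$\sup g=g(\pi,\dots,\pi)\le\{2/\varepsilon(1/d)\}^d\,g(1/d,\dots,1/d)\le AF(1).$$
If $|k|_1\le1$, then $g(k)\le F(|k|_1)\le\max\{F(r),S(r)\varepsilon(|k|_1)\}$. If $|k|_1>1$, then $g(k)\le AF(1)\le AS(r)$. These bounds prove (S9). ∎

We next measure how far $f-f(0)$ is from a multiple of $\varepsilon$ at scale $r$. Within $B_1$, the restriction of $\varepsilon$ to a root line is affine in $z$, with slope in $[1,2]$. For $k\in B_1$ with $\alpha\cdot k\ne0$, put
$$p_\alpha(k)=\frac{\partial_\alpha f(k)}{\partial_\alpha\varepsilon(k)}.$$
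By Lemma 6, $p_\alpha$ is nonnegative and is nonincreasing in $|t|$ along the line. For $0<r\le1$, define
$$m(r)=\inf\{p_\alpha(k):\ \alpha\text{ a root},\ k\in B_r,\ \alpha\cdot k\ne0\},$$
$$\Delta(r)=S(r)-m(r),\qquad H_r=f-f(0)-m(r)\varepsilon .$$
The function $m$ is nonincreasing, and $H_r$ is root-monotone on $B_r$. Therefore (S7) gives
$$0\le H_r\le\Delta(r)\varepsilon(r)\ \text{ on }B_r,\qquad 0\le m(r),\,\Delta(r)\le S(r).\tag{S10}$$

**Lemma 7.** *Let $r_j=8^{-j}$, $E_j=r_j/(32d)$ and $I_j=\{E_{j+1}<1-\lambda\le E_j\}$ for $j\ge0$. Then*
$$\nu(I_j)\le Ar_j^{d+2}\Delta(r_j)\le Ar_j^dF(r_j),\qquad\sum_{j\ge0}\Delta(r_j)\le6S_* .$$

*Proof.* Only $|q|_\infty\le32E_j$ contributes to $\nu(I_j)$. For such $q$ and $t\in[E_j,2E_j]$, the point $q+te_1$ lies in $B_{r_j}$. On this segment, (S8) gives
$$-\partial_z^2H_{r_j}\ge A^{-1}E_j^{-5}\mu(I_j),$$
and $z$ ranges over an interval of length at least $E_j^2$. Taking a second difference over this interval and using (S10), we get $\mu(I_j)\le AE_jr_j^2\Delta(r_j)$. Integration over $q$ and (S10) prove the first assertion.

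For the second, assume $S_*<\infty$. Fix $r\le1$ and $\delta>0$, and put $r'=r/8$ and $t=r/4$. Choose a root $\alpha$ and a point $k=q+t_0\alpha\in B_{r'}$, with $q\perp\alpha$ and $t_0>0$, such that $p_\alpha(k)\le m(r')+\delta$. Then $t_0\le t$ and $q+t\alpha\in B_r$. We use (S7), the monotonicity of $S$, and the monotonicity of $p_\alpha$ along this line:
$$\begin{aligned}\Delta(r)\varepsilon(t)&\le H_r(te_1)\le H_r(q+t\alpha)\\&\le H_r(k)+2\{m(r')+\delta-m(r)\}\varepsilon(t)\\&\le\{S(r')-m(r)\}\varepsilon(r')+2\{m(r')+\delta-m(r)\}\varepsilon(t).\end{aligned}$$
Since $\varepsilon(r')\le\varepsilon(t)/2$, letting $\delta\downarrow0$ gives
$$\Delta(r)\le\tfrac12\Delta(r/8)+\tfrac52\{m(r/8)-m(r)\}.$$
Sum this over $r=r_0,\dots,r_J$. The terms in $m$ telescope, and
$$\sum_{j\le J}\Delta(r_j)\le\Delta(r_{J+1})+5m(r_{J+1})\le6S_* .\qquad∎$$

### S2.3 Proof of Theorem 2

*Proof.* The mass of $\mu$ and the values $\omega(x)$ for $x\neq0$ are, up to sign, Fourier coefficients of $f-f(0)$. By (S9), they and the mass of $\nu$ are at most $AF(1)$ in absolute value.

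(i) By (S9), $F(r)\le A(1+n^2r^2)F(1/n)$ for $r\le1$ and $n\ge1$. For $l\in\{0,1\}$, Lemma 7 therefore gives
$$\begin{aligned}\int e^{-n(1-\lambda)}(1-\lambda)^l\,d\nu&\le AF(1)e^{-nE_0}+A\sum_je^{-nE_{j+1}}r_j^{d+l}F(r_j)\\&\le An^{-d-l}F(1/n).\end{aligned}\tag{S11}$$
By symmetry, assume $x_1=|x|_\infty=n$. For $n\ge2$, combine (S6) with the case $l=0$. The case $n=1$ was covered above.

(ii) The inequality $F(r)\le\frac12r^2\sum_xx_1^2|\omega(x)|$ and the identity $S_*=\lim_{r\downarrow0}S(r)$ give the lower bound. For the upper bound, (S6) and Lemma 7 give
$$\sum_x|x|^2|\omega(x)|\le AF(1)+A\int(1-\lambda)^{-d-2}d\nu\le AF(1)+A\sum_j\Delta(r_j)\le AS_* .$$
If $G$ has a finite second moment, expanding $f=1/\hat G$ at the origin gives $S_*=\xi_2^2/(d\chi)$. This proves (3).

(iii) Let $\Phi$ be the spectral measure of $G$ on the torus. Equation (1) says that $f\,d\Phi=dk/(2\pi)^d$, so $f>0$ almost everywhere. A zero of $f$ away from the origin would force $f$ to vanish on some $B_r$, by Lemma 6 and (S7). Hence there is no such zero. Also, $\Phi(\{0\})=0$ because $G$ vanishes at infinity. Thus, for every $d\ge2$,
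$$G(x)=\int_{[-\pi,\pi]^d}\frac{e^{ik\cdot x}}{f(k)}\,\frac{dk}{(2\pi)^d}.\tag{S12}$$

On $[-\pi,\pi]^d$, Lemma 6 and $f\ge0$ give
$$f(k)\ge f(|k|_\infty e_1)\ge A^{-1}\min(1,n^2|k|^2)f(e_1/n).$$
By Poisson summation, the Fourier series of $e^{-|x|^2/n^2}$ is at most $An^de^{-n^2|k|^2/4}$ on this set. Since $G\ge0$ and $d\ge3$,
$$\chi_n\le A\sum_xe^{-|x|^2/n^2}G(x)\le\frac A{f(e_1/n)}\int_{\mathbb R^d}e^{-|k|^2/4}\max(1,|k|^{-2})\,dk\le\frac A{f(e_1/n)}.$$

Conversely, consider the autocorrelation of the indicator of $\{0,\dots,n\}^d$, divided by $(n+1)^d$. It is bounded by the indicator of $[-n,n]^d$. Its Fourier series is nonnegative and is at least $n^d/4$ on $B_{1/n}$. On this set $f\le f(e_1/n)$, so (S12) gives $\chi_n\ge A^{-1}/f(e_1/n)$. The last claim follows from (i) and $F(r)\le f(re_1)$. ∎

### S2.4 Proof of Corollary 1

*Proof.* For $h=0$ and $\beta\le\beta_c$, the plus and free states coincide (Aizenman et al., 2015). We use the following facts from Duminil-Copin and Panis (2025, Section 1), where $L=L(\beta)\ge1$ is their sharp length and $L(\beta_c)=\infty$.

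- (a) For $x\ne0$, $G(x)\le A\min(|x|_\infty,L)^{2-d}e^{-|x|_\infty/(AL)}$.
- (b) For $2\le|x|_\infty\le L$, $G(x)\ge A^{-1}|x|^{2-d}$ if $d\ge5$, and $G(x)\ge A^{-1}/(|x|^2\log|x|)$ if $d=4$.
- (c) For $d=3$, $\beta=\beta_c$ and large $n$,
$$G(ne_1)\Big\{\chi_{4n}+n\sum_{j=0}^{4n}(j+2)G(je_1)\Big\}\ge A^{-1}.$$
- (d) The Messager–Miracle-Solé inequalities hold: $G(je_1)$ is nonincreasing in $j\ge0$, and $G(x)\ge G(|x|_1e_1)$.

At $\beta_c$, fact (b) gives $\chi_n\ge n^2/A$ for $d\ge5$, and $\chi_n\ge n^2/(A\log n)$ for $d=4$ and $n\ge2$.

For $d=3$, fact (d) gives $n^3G(ne_1)\le A\chi_{4n}$ and $\sum_{j\le4n}j^2G(je_1)\le A\chi_{4n}$. Fact (a) gives $(j+2)G(je_1)\le A$ and $\chi_{4n}\le An^2$. Splitting the sum in (c) at $j=\chi_{4n}^{1/2}$ shows that the braces are at most $An\chi_{4n}^{1/2}$. Hence $\chi_{4n}^{3/2}\ge n^2/A$, and so $\chi_n\ge n^{4/3}/A$.

The pointwise bounds now follow from Theorem 2(iii). That part also gives $f(0)=0$ at $\beta_c$, so $S_*$ is comparable to $\sup_nn^2/\chi_n$. Theorem 2(ii) proves the criterion and the case $\beta=\beta_c$, $d\ge5$.

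For $0<\beta<\beta_c$ and $d\ge5$, facts (a) and (b) give $\sum_x|x|^2G(x)\le AL^4$ and $\chi\ge L^2/A$. Now apply (3). The case $\beta=0$ is immediate. ∎

### S2.5 Proof of Theorem 3

*Proof.* We use two classical identities. The Fourier transform of $|x|^{s-d}$ is $\gamma_s|k|^{-s}$. Away from the origin, the inverse Fourier transform of $|k|^s$ is $-\gamma'_s|x|^{-d-s}$. The constants are
$$\gamma_s=\frac{2^s\pi^{d/2}\,\Gamma(s/2)}{\Gamma(\frac{d-s}2)},\qquad\gamma'_s=\frac{2^s\,\Gamma(\frac{d+s}2)}{\pi^{d/2}\,|\Gamma(-s/2)|}.$$

For a Schwartz function $\psi$, the hypothesis gives
$$n^{-s}\sum_xG(x)\psi(x/n)\to a_0\int|x|^{s-d}\psi(x)\,dx .$$
Take $\hat\psi$ compactly supported away from the origin. By (S12) and Poisson summation, $n^{-s}/f(k/n)$ converges to $a_0\gamma_s|k|^{-s}$ as a distribution on $\mathbb R^d\setminus\{0\}$. On each bounded set, these functions are eventually monotone in every $|k_j|$, and the limit is continuous. Convergence therefore holds at each point with no zero coordinate. At such points,
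$$n^sf(k/n)\to|k|^s/(a_0\gamma_s).$$

In particular, $f(0)=0$ and $F(1/n)\le f(1/n,\dots,1/n)=O(n^{-s})$. By (S9), $n^sf(k/n)=O(1+|k|^2)$ uniformly in $n$. For $\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$, dominated convergence gives
$$n^s\sum_x\omega(x)\psi(x/n)=\int n^sf(k/n)\hat\psi(k)\,\frac{dk}{(2\pi)^d}\longrightarrow-\frac{\gamma'_s}{a_0\gamma_s}\int\frac{\psi(x)}{|x|^{d+s}}\,dx .\tag{S13}$$

It remains to pass from averages to single points. Let $x_1=|x|_\infty=n\ge3$ and $y\sim x$. By (S6), the support of $\nu$, and (S11) with $l=1$,
$$|\omega(x)-\omega(y)|\le\int\lambda^{n-3}(1-\lambda+|q|_\infty)\,d\nu=O(n^{-d-s-1}).$$
Interpolate $x/n\mapsto n^{d+s}\omega(x)$ multilinearly. The last estimate and Theorem 2(i) show that these functions are locally bounded and equicontinuous on $\mathbb R^d\setminus\{0\}$. Thus the convergence in (S13) is locally uniform, and
$$-\omega(x)\sim\frac{\gamma'_s}{a_0\gamma_s}\,|x|^{-d-s}.$$
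The identity $\Gamma(s/2)|\Gamma(-s/2)|=2\pi/\{s\sin(\pi s/2)\}$ gives the stated constant. ∎
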